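# A finiteness theorem for the Chow group of zero-cycles of a rationally connected variety over a number field

Claude

*Autonomous unpublished manuscript*

**Summary.** *Let X be a smooth projective rationally connected variety over a number field, with a zero-cycle of degree one. Assuming that Tate–Shafarevich groups of abelian varieties are finite, we show that only finitely many classes of zero-cycles on X vanish over every completion.*

Let $X$ be a smooth projective variety over a field $k$, and let $A_0(X)$ be its Chow group of zero-cycles of degree zero. If $X$ is rationally connected, one integer kills $A_0(X_F)$ for all fields $F\supset k$ ([CT05], Prop. 11). The group is expected to be finite when $k$ is a $p$-adic field or a number field.

Over a $p$-adic field, the prime-to-$p$ part was shown to be finite in [CT05] for compactifications of linear groups, and later in general ([SaSa10], [CT11]). Over a number field one must also control the classes that vanish everywhere locally. This is known for surfaces and for some special families. We treat all dimensions, **under the following standard conjecture**.

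**(Ш)** *The Tate–Shafarevich group of every abelian variety over a number field is finite.*

**Theorem.** *Assume* (Ш). *Let $X$ be a smooth projective rationally connected variety over a number field $k$, with a zero-cycle of degree one. Then the kernel of*
$$A_0(X)\to\prod_v A_0(X_{k_v})$$
*is finite.*

It follows that $A_0(X)$ is finite up to $p$-primary torsion for the residue characteristics $p$ of the bad places. It also follows that the $p$-adic conjecture implies the finiteness of $A_0(X)$ (§5).

The idea is to write a zero-cycle as a product $b\times\zeta$. Here $\zeta$ is a point of the Jacobian of a curve $C$, and $b$ is a zero-cycle on a variety of maps $C\to X$. We then find a field over which $b$ is divisible and from which $\zeta$ is a norm.

In §1 we give a criterion for $b$ to become divisible over the function field of a simply connected variety. In §2 we construct the norm; this is the only use of (Ш). In §3 we construct $b$ for a degenerate curve. In §4 we smooth that curve and prove the theorem. Earlier work is discussed in §5.

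Fields have characteristic zero. A *variety* is smooth, quasi-projective and geometrically irreducible. We fix a prime $\ell$ and a power $N>1$ of $\ell$, and put $\Lambda=\mathbf Z/N$.

## §1. Trivializations of zero-cycles

For $f:W\to T$ smooth of relative dimension $d$, put $h(W/T)=Rf_!\Lambda(d)[2d]$. This complex commutes with base change. Its cohomology sheaf $H_i$ in degree $-i$ has stalks $H_i(W_{\bar t},\Lambda)$. It is $\mathbf A^1$-invariant and functorial for finite correspondences with coefficients in $\Lambda$ ([SV96], [CD16]). Homotopies are taken in the derived ∞-category.

A zero-cycle $b$ defines a map $\Lambda\to h(W)$. A *trivialization* of $b$ is a class of null-homotopies of this map. A *2-trivialization* is the same notion for the truncation of $h(W)$ that keeps only $H_0,H_1,H_2$. Two 2-trivializations over a base differ first by a section of $H_1$. Where that section vanishes, they differ by an $H_2$-torsor. We call this torsor their *agreement space*; it is an algebraic space étale over the base.

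A *chain* over a field $F$ is a finite correspondence $\rho$ from $\mathbf A^1_F$ to $W_F$. If $\rho(1)-\rho(0)\equiv b \pmod N$, then $\rho$ defines a trivialization of $b$, which we call *algebraic*. In that case $b$ is divisible by $N$ in the Suslin homology group $h_0(W_F)$.

On a smooth affine curve every trivialization is algebraic. This is Kummer theory for the Picard group relative to the points at infinity ([SV96], §3). By the Lefschetz theorem, over an algebraically closed field every 2-trivialization on any variety is therefore algebraic.

**Lemma 1.** *Let $T$ be an affine variety, and let $\phi_0,\phi_1:Q\to H$ be morphisms of smooth quasi-projective $T$-schemes. Let $Y$ be a regular affine scheme with a morphism $Y\to Q$ and a $T$-morphism $\gamma:Y\times\mathbf A^1\to H$ joining $\phi_0$ to $\phi_1$.*

*(i) For large $d$ there are an algebraic space $D_d$, smooth and of finite type over $Q$, a lift $Y\to D_d$, and a trivialization of $\phi_1-\phi_0$ over $D_d$. This trivialization extends that of $\gamma$ and is algebraic at every field-valued point.*

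*(ii) Suppose $T=\operatorname{Spec}k$ with $k\subset\mathbf C$, and $Y$ of finite type. Let $P$ be the space of pairs formed by $q\in Q(\mathbf C)$ and a continuous path from $\phi_0(q)$ to $\phi_1(q)$. Let $(K,K_0)$ be a finite CW pair, and let $K\to P$ extend a map $K_0\to Y(\mathbf C)$. For large $d$, the map $K_0\to D_d(\mathbf C)$ extends to $K$ in such a way that the trivialization along $K$ is the one given by the paths.*

*Proof.* By Jouanolou's device we may suppose $Q$ and $H$ affine. Embed $H$ in $\mathbf A^s_T$ and split the normal sequence. Addition maps the normal bundle to $\mathbf A^s_T$. This map is étale on a neighbourhood $\tilde H$ of the zero section, and $\tilde H$ retracts onto $H$.

Let $Q_d$ parametrize pairs $(q,g)$, where $g:\mathbf A^1\to\mathbf A^s$ has degree at most $d$ and $g(i)=\phi_i(q)$ for $i=0,1$. It is the product of $Q$ and an affine space. The pull-back $E=g^*\tilde H$ is a smooth family of affine curves over $Q_d$, with two sections $e_0,e_1$ and a morphism to $H$.

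The complex $h(E/Q_d)$ lies in degrees $-1$ and $0$. So the trivializations of $e_1-e_0$ form a constructible sheaf of sets. Let $D_d$ be its étale space over $Q_d$. Over $Y$, the map $\gamma$ gives a section $\mathbf A^1\to E$ through $e_0$ and $e_1$. This proves (i).

For (ii), approximate the paths uniformly on $K$ by polynomial paths in $\mathbf C^s$ with the same ends, keeping those given over $K_0$. They lift uniquely to $\tilde H(\mathbf C)$ near the zero section. The lifts form a continuous family of paths from $e_0$ to $e_1$ in the curves $E$, and so define a map $K\to D_d(\mathbf C)$. ∎

The lemma also applies to a *string* of $j$ consecutive paths $\mathbf A^1\to H$. One uses $H^j$ and $Q\times H^{j-1}$, and adds the projections.

Now let $W$ be a variety with a rational point $w_0$, and let $b=b^+-b^-$ have degree zero, with $b^\pm$ effective. Let $H_n$ be the Hilbert scheme of curvilinear subschemes of length $n$ of $W\times\mathbf A^r$. We increase $r$ whenever convenient. The scheme $H_n$ is smooth, and its universal family is a finite correspondence to $W$.

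For integers $m,e$, put $Q=H_m\times\mathbf P^1$ and define $\phi_0,\phi_1:Q\to H_n$ as follows.

- The map $\phi_0$ is constant. Its value is a reduced subscheme whose cycle in $W$ is $b^-+(Nm+e+2)w_0$.
- The subscheme $\phi_1(u,p)$ is the disjoint union of a fixed reduced subscheme with cycle $b^++ew_0$, of $N$ translates of $u$, and of a double point over $w_0$ with direction $p$ in a fixed plane.

The image of $\phi_1-\phi_0$ in $W$ is $b$ modulo $N$.

**Lemma 2.** *For large $m,e$, a given algebraic trivialization of $b$ over a field $F$ is defined by a string from $\phi_0$ to some $\phi_1(q)$, with $q\in Q(F)$. If $b$ is zero in $h_0(W_F)$, a string joins any two subschemes with cycles $b^-+ew_0$ and $b^++ew_0$.*

*Proof.* Linear interpolation in extra coordinates allows us to change embeddings. So only finite curvilinear schemes with a map to $W$ matter.

Any two such schemes with the same cycle are joined by a string with constant cycle. Indeed, on a component $\operatorname{Spec}F'[t]/t^i$, the substitution $t\mapsto st$ contracts the map to a closed point $w$. The part over $w$ is then $\operatorname{Spec}F(w)[y]/(f)$ with $f$ monic, and we interpolate $f$ linearly. Strings with constant cycle do not change trivializations.

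Normalize the components of the given chain and reverse those with negative coefficient. We obtain a path from $b^-+Nu^-+c$ to $b^++Nu^++c$, with $u^\pm$ and $c$ effective.

For every effective $c$ there is an effective $c'$ such that a path joins $c+c'$ to a multiple of $w_0$. To find it, apply Riemann–Roch on a curve through $c$ and $w_0$, with a function equal to $1$ at infinity. Use this path at both ends, in opposite directions, to remove $c$. Treat $u^-$ in the same way, using $N$ copies of the path. ∎

**Lemma 3.** *Let $k\subset\mathbf C$, let $m$ be large, and form $P$ from these maps $\phi_0,\phi_1$. Then $\pi_0(P)$ is the set of 2-trivializations of $b$ over $\mathbf C$. On each component, the map $\pi_1(P)\to H_2(W(\mathbf C),\Lambda)$ is an isomorphism.*

*Proof.* Let $U$ be the curvilinear Hilbert scheme of $i\ge2$ points in a ball of large dimension, and $U^0$ its reduced locus. Then $\pi_1(U^0)=S_i$ and $H_2(U^0,\mathbf Z)=H_2(S_i,\mathbf Z)$. The complement is an irreducible divisor whose meridian is a transposition. So $U$ is simply connected.

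The group $H_2(S_i,\mathbf Z)$ is zero or is generated by the torus of two disjoint transpositions. This torus bounds in $U$. The exact sequence
$$H_2(U^0,\mathbf Z)\to H_2(U,\mathbf Z)\to\mathbf Z\to\mathbf Z/2\to0$$
shows that $H_2(U,\mathbf Z)$ is generated by the line $\epsilon$ of directions of a double point, whose intersection number with the divisor is $-2$.

Under $H_n\to\operatorname{Sym}^n(W\times\mathbf A^r)$, the preimages of small neighbourhoods are products of such spaces and of balls. This map is therefore an isomorphism on $\pi_1$. The Leray sequence of the universal covers shows that it is surjective on $\pi_2$, with kernel generated by the lifts of $\epsilon$. These lifts are all homologous, since one can move a third point along any loop of $W$.

By the Dold–Thom theorem, $\pi_i(\operatorname{Sym}^nW)=H_i(W,\mathbf Z)$ for $i=1,2$ and $n$ large. The factor $\mathbf P^1$ of $Q$ maps to $\epsilon$. The homotopy sequence of $P\to Q\to H_n$ thus makes $\pi_0(P)$ a torsor under $H_1(W,\mathbf Z)/N$, and gives
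$$0\to H_2(W,\mathbf Z)/N\to\pi_1(P)\to H_1(W,\mathbf Z)[N]\to0.$$
Compare this with the universal coefficient sequence. ∎

Over a number field, call a 2-trivialization *locally algebraic* if it is algebraic over every completion.

**Proposition 4.** *Let $k\subset\mathbf C$, and let $\tau$ be a 2-trivialization of $b$ over $k$.*

*(i) There is a $k$-variety $Y$ such that $\tau$ is algebraic over $k(Y)$. In particular, if $k$ is a number field, $\tau$ is algebraic at almost all places.*

*(ii) If $k$ is a number field and $\tau$ is locally algebraic, $Y$ can be chosen with points in all completions.*

*(iii) In that case there is a projective, geometrically simply connected variety $D$, with points in all completions, such that $b$ is divisible by $N$ in $h_0(W_{k(D)})$.*

*Proof.* We use the following construction three times. Take finitely many integral $k$-schemes $Y_i$ of finite type. Suppose each carries, over its function field, an algebraic trivialization whose difference with $\tau$ vanishes in $H_1$. Shrink them and apply Lemmas 2 and 1 to their disjoint union.

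By Lemmas 1(ii) and 3, for large $d$ all the $Y_i(\mathbf C)$ lie in one geometric component $D'$ of $D_d$. This component is therefore defined over $k$. For large $d$, moreover, $\pi_1(D'(\mathbf C))$ maps onto $H_2$. So the agreement space $\tilde D\to D'$ of $\tau$ and the universal trivialization is geometrically connected. At each of its points $\tau$ is algebraic.

(i) Start from a finite extension of $k$ over which $\tau$ is algebraic. Take for $Y$ a dense affine open subset of $\tilde D$. The last assertion follows from Lang–Weil and Hensel's lemma.

(ii) The variety of (i) has local points outside a finite set of places. At each place $v$ of this set, a chain defining $\tau_v$ is defined over a finitely generated field $k(Y_v)\subset k_v$. Apply the construction to $Y$ and the $Y_v$. The new space $\tilde D$ has local points everywhere, and so do its dense open subsets.

(iii) Apply the construction to the variety $Y$ of (ii). Its trivialization is $\tau$, so $\pi_1(Y(\mathbf C))\to\pi_1(P)$ is trivial by Lemma 3. For large $d$, the map to $\pi_1(D'(\mathbf C))$ is then trivial.

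Let $\Delta$ be a smooth projective model of $D'$. By purity, its finite étale covers extend to $D'$. Choose a $k(Y)[[s]]$-arc centred at the $k(Y)$-point of $D'$, with generic point in an open subset common to $D'$ and $\Delta$. Its centre on $\Delta$ gives, after shrinking $Y$, a morphism $Y\to\Delta$ that is trivial on geometric étale fundamental groups. It is therefore trivial on $H_1(-,\mathbf Z)$.

We may suppose $\dim\Delta\ge2$. Let $U$ parametrize complete intersection curves of a large multidegree in $\Delta$ that are geometrically integral with at most one node. Its complement in the affine space of equations has codimension at least two. Let $\mathcal S\to U$ parametrize effective divisors of a large degree $n$, prime to $\ell$, in the smooth loci of these curves.

The pairs $(\Gamma,y)$ with $y\in Y$ mapping to a smooth curve $\Gamma$ form a variety $Y'$ with local points everywhere. The divisor $ny$ defines $Y'\to\mathcal S$. The composite with $\mathcal S\to\operatorname{Alb}^n_\Delta$ is constant, so $Y'$ maps to the fibre $\mathcal S_a$ over a rational point. Let $\bar{\mathcal S}_a$ be a smooth compactification of this fibre.

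A general geometric fibre of the smooth surjection $\mathcal S_a\to U$ is a projective bundle over an abelian variety. Its fundamental group is
$$\ker\big(H_1(\Gamma,\mathbf Z)\to H_1(\Delta,\mathbf Z)/\text{torsion}\big).$$
This group maps onto $\pi_1(\bar{\mathcal S}_a(\mathbf C))$, because $U$ is simply connected. A vanishing cycle specializes to the loop of the torus $\mathbf G_m$ in the Jacobian of a nodal curve. It thus lies on a rational curve and dies in a compactification. Vanishing cycles generate the kernel of $H_1(\Gamma,\mathbf Z)\to H_1(\Delta,\mathbf Z)$.

Hence $\pi_1(\bar{\mathcal S}_a(\mathbf C))$ is finite and injects into $\pi_1(\operatorname{Sym}^n\Delta)=H_1(\Delta,\mathbf Z)$. The map of arithmetic fundamental groups $\pi_1(Y')\to\pi_1(\bar{\mathcal S}_a)$ therefore factors through $\operatorname{Gal}(\bar k/k)$. This section defines a $k$-form $D$ of the universal cover, to which $Y'$ lifts. Finally, $b$ is divisible over $k(\Delta)$, hence over $k(D)$ by a transfer of degree $n$. ∎

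## §2. Norms on Jacobians

In this section $F$ is a number field that contains $\mu_\ell$ and has a complex place.

**Definition.** A smooth projective curve over $F$, with Jacobian $A$, is *general* if the following hold.

- It has genus at least $5$, and its canonical bundle is a square.
- The Galois image on $A[2]$ contains the commutator subgroup $\Omega$ of the orthogonal group of this theta characteristic.
- If $\ell$ is odd, the Galois image on $A[\ell]$ is the symplectic group.
- At some prime not dividing $2\ell$, it has a regular model whose special fibre is geometrically integral with exactly one node.

At such a *nodal prime*, the Néron model has connected fibre, and inertia acts on $A[2]$ by a transvection, which is not in $\Omega$.

**Proposition 5.** *Assume* (Ш). *Let $A$ be the Jacobian of a general curve, and let $a\in A(F)$. Let $D$ be a projective, geometrically simply connected variety with points in all completions. There is a finite extension $L/F$ such that $D_L$ has a zero-cycle of degree prime to $\ell$ and a prime-to-$\ell$ multiple of $a$ is a norm from $A(L)$.*

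*Proof.* **A curve in $D$.** We may suppose $\dim D\ge2$. Consider complete intersection curves of sufficiently ample classes whose sum with $K_D$ is divisible by $2$. Their first homology is spanned by one orbit of vanishing cycles, and some member has an $E_6$ singularity. By Janssen's theorem ([Be86], Théorème 3), the monodromy group is the stabilizer in $\mathrm{Sp}(\mathbf Z)$ of the theta characteristic.

Members that are not geometrically integral occur in codimension at least two. The complement of such a subset in affine space satisfies strong approximation off one place ([HW16], Lemma 1.8). Hilbert conditions can be imposed by congruences at auxiliary primes ([Ek90]). We therefore find a general curve $B\subset D$, with Jacobian $A'$, such that:

- $B$ has local points at the bad places of the family and geometrically integral reduction elsewhere, so it has divisors of degree one everywhere locally;
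- the joint Galois images for $A\times A'$ contain $\Omega\times\Omega'$ and, for odd $\ell$, $\mathrm{Sp}\times\mathrm{Sp}$;
- $A$ has good reduction at a nodal prime $w'$ of $B$.

Let $w$ be a nodal prime for $A$. These properties persist in solvable extensions unramified at $w$ and $w'$.

Let $c\in Ш(A')$ be the $\ell$-primary part of the class of $\operatorname{Pic}^1_B$. If $c=0$, then $B$ has a divisor of degree prime to $\ell$, by the Hasse principle for the Brauer group. Suppose $c\ne0$. Let $\alpha'\in\operatorname{Sel}_\ell(A')$ lift a multiple of $c$ of order $\ell$, and let $\alpha$ be the Kummer class of $a$.

By induction on the order of $c$, it suffices to find an extension as above that kills this multiple and from which a prime-to-$\ell$ multiple of $a$ is a norm. If $\alpha=0$, then $a$ is a norm from every extension of degree $\ell$, and we ignore $A$ in what follows.

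**Twists.** Let $p\in\{2,\ell\}$, and let $\chi$ be a character of order $p$ with field $L$. Let $A_\chi$ be the kernel of the norm $R_{L/F}A\to A$, and let $\lambda$ be $1$ minus a generator of $\operatorname{Gal}(L/F)$. Then $A_\chi[\lambda]=A[p]$. Write $\operatorname{Sel}(A,\chi)\subset H^1(F,A[p])$ for the $\lambda$-Selmer group, and put $\operatorname{Sel}(A,1)=\operatorname{Sel}_p(A)$. The following facts hold for both $A$ and $A'$.

(a) Suppose a class comes from $A_\chi(F)$. Then it dies in $H^1(L,A)$. If it is the Kummer class of $a$, then $a$ is a norm from $L$. Both statements follow from $A[p]=A\cap A_\chi$ inside $R_{L/F}A$.

(b) The local conditions are maximal isotropic for quadratic forms refining the Tate pairings. These forms do not depend on $\chi$, and their sum vanishes on global classes ([PR12], §4, and [Mo19], §4, for $p=2$; [MR07], Prop. A.7, for odd $p$).

(c) The intersection of the local conditions for $A$ and $A_\chi$ is the image of the local norms, by the local form of (a). So they coincide if $\chi$ is locally trivial, or if it is unramified and the Néron fibre is connected. They are complementary at a good prime $v\nmid p$ where $\chi$ ramifies.

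(d) Under (Ш), the dimension of $Ш(A_\chi)[\lambda]$ is even in two cases. The first is $p=2$: the symmetric theta divisor descends to every twist, so the Cassels–Tate pairing is alternating. The second is that $p$ is odd, $A$ and its polarization come from a subfield of index two, and $L$ is dihedral over that subfield ([MR07], Theorem A.12).

It is therefore enough to achieve $\operatorname{Sel}(A,\chi)=\langle\alpha\rangle$ and $\operatorname{Sel}(A',\chi)=\langle\alpha'\rangle$ in one of these cases.

Poitou–Tate duality and (b) give the following *exchange rule*. Suppose that at one good prime the unramified condition is replaced by a complementary maximal isotropic one.

- If the Selmer group maps onto $H^1_{\rm nr}$, the new group is the kernel of this map.
- If $H^1_{\rm nr}$ is a line and the map is zero, the new group contains the old one with codimension one. Indeed, a hyperbolic plane has just two isotropic lines.

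**Choice of primes.** Let $\Sigma$ be a finite set containing the infinite places, the bad primes, the primes over $2\ell$ and all primes already used. Suppose $O_\Sigma$ is principal. By class field theory, if the Frobenius of $v\notin\Sigma$ is trivial on the $p$-th roots of the $\Sigma$-units, there is a character of order $p$ ramified exactly at $v$ and trivial on $\Sigma$.

For $p=2$, suppose instead that Frobenius acts on these roots like a generator of tame inertia at $w$. Then there is a character ramified exactly at $v$, inert at $w$ and trivial on the rest of $\Sigma$. The same holds for $w'$.

In all cases Frobenius may be multiplied by any commutator. The groups $\Omega$ and $\mathrm{Sp}$ are perfect. Their natural modules are absolutely irreducible and have zero $H^1$ ([JP76] for $\Omega$). So we may prescribe the action $\sigma$ of Frobenius on $A[p]\times A'[p]$ within its coset modulo these groups. We may also prescribe the maps from the two Selmer groups to the groups $H^1_{\rm nr}$, which are the coinvariants of $\sigma$.

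The group $\mathrm{Sp}$ has elements with fixed space of dimension $0$ and $1$. The group $\Omega$ has elements with fixed space of dimension $0$ and $2$, and its nontrivial coset has elements with fixed space of dimension $1$. To see this, use orthogonal sums: an anisotropic plane has an isometry of order $3$ without fixed vectors, and a four-dimensional space of minus type has one of order $5$.

A prime at which $\sigma$ has no fixed vector on one factor does not affect that factor. When $p=\ell$, we always make $\alpha$ and $\alpha'$ vanish at the new prime. They then remain in the Selmer groups.

**The case $\ell=2$.** A prime with two-dimensional fixed space lowers by $2$ the dimension of a Selmer group of dimension at least $3$. A character inert at the nodal prime, ramified at a prime with one-dimensional fixed space, changes its parity.

If $A(F)$ has even rank, first apply these moves to $A$ alone until its Selmer group is $\langle\alpha\rangle$. We obtain a quadratic extension from which $a$ is a norm and over which $A$ has odd rank. Replace $F$ by this extension and $a$ by a preimage.

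We may thus suppose that $\operatorname{Sel}_2(A)$ has odd dimension. Use $w'$ to make the dimension for $A'$ odd; this does not affect $A$. Then reduce both dimensions to one.

**The case of odd $\ell$.** Change parities of $2$-Selmer groups as above, first using $w$ and then, if necessary, $w'$. By (d), we obtain a quadratic extension $F'/F$ over which $A$ and $A'$ both have odd rank. Their $\ell$-Selmer groups over $F'$ have odd dimension.

Over $F'$, twist by products of characters $\chi_v/\bar\chi_v$. Here $v$ is split over $F$, the character $\chi_v$ is as above with $\Sigma$ stable under conjugation, and the bar denotes conjugation over $F$. The resulting fields are dihedral over $F$. Take $\sigma$ with one-dimensional fixed space on $A[\ell]$ and none on $A'[\ell]$.

The new conditions at $v$ and $\bar v$ are the unique ramified isotropic lines. So the Selmer group remains stable under conjugation, and the exchange rule applies to each eigenspace. Put
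$$s^+=\dim\operatorname{Sel}^+-1,\qquad s^-=\dim\operatorname{Sel}^-.$$
Their sum is even. At each step we can lower each positive coordinate by one, while a zero coordinate becomes one. We eventually reach $(0,0)$. Then do the same for $A'$. ∎

## §3. Lifting zero-cycles to Weil restrictions

Let $X$ be a projective rationally connected variety of positive dimension over a number field $k$, and let $x_0\in X(k)$. A smooth scheme over a field is *split* if it has a geometrically irreducible component.

**Lemma 6.** *There is a variety $V$ of very free maps $\gamma:\mathbf P^1\to X$ with $\gamma(0)=x_0$, such that evaluation at $1$ is a smooth morphism $V\to X$ all of whose fibres are split.*

*Proof.* Over any field, the scheme of very free maps through two given rational points is split ([KoSz03], Theorem 16). By noetherian induction, some finite union $V'$ of components of the scheme of pointed very free maps has split fibres over $X$.

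We merge these components as in [TX26], Lemma 3.1. Let $\operatorname{Spec}\kappa$ be the étale scheme of components of $V'$, and embed it in $\mathbf P^1\setminus\{0\}$. Blow up $\mathbf P^1\times\mathbf A^1$ along $\operatorname{Spec}\kappa\times\{0\}$. The variety $R_{\kappa/k}V'$ parametrizes maps of the special fibre that contract its handle to $x_0$. These pointed maps are unobstructed.

Take the component of the smooth locus of the relative scheme of pointed maps that contains them, and mark one more point. Evaluation to $X\times\mathbf A^1$ is smooth at marks on the teeth. So over each point of $X$, the locus where it is smooth has a geometrically irreducible component. That component meets the part over $\mathbf A^1\setminus\{0\}$. Reparametrize these maps so that the mark is $1$. They lie in one geometrically irreducible component $V$. ∎

The maps $\psi_t(s)=(s+t)/(s^2+ts+1)$ have degree $2$ for all $t\in\mathbf A^1$. They send $\infty$ to $0$ and $0$ to $t$. Let $Z$ be the component containing all $\gamma\circ\psi_t$ of the scheme of very free maps sending $\infty$ to $x_0$.

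Evaluation at $0$ is a smooth map $Z\to X$ with geometrically irreducible generic fibre. It factors as $Z\to X^\sharp\to X$. Here $X^\sharp$ is the algebraic space of components of the fibres, which is étale over $X$ ([Ro11]). It need not be separated. Cohomology with compact supports on $X^\sharp$ is defined by extension by zero to $X$.

We have a morphism
$$V\times\mathbf A^1\to Z\to X^\sharp. \tag{1}$$
At $t=0$ it is constant, with value a rational point $x_0^\sharp$. At $t=1$ it is smooth, with open image $X^\flat$. Both $X^\flat$ and $X^\sharp$ coincide with $X$ over a dense open set $X^0$.

For $K/k$ finite Galois, let $W_K$ be the Weil restriction of $Z_K$ along $X^\sharp_K\to X^\sharp$. It is a variety. Over $\bar k$ it is the fibre power of $Z$ over $X^\sharp$ indexed by the embeddings of $K$. There are diagonal maps $Z\to W_K\to W_{K'}$ for $K\subset K'$. The words "for $K$ large" refer to these maps. For $K$ large, any given point of $X^\sharp$ over a finite extension of $k$ or of $k_v$ lifts to $W_K$.

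**Lemma 7.** *Let $F/k_v$ be finite and let $x\in X^\sharp(F)$. For $K$ large, two given $F$-points of $W_{K,x}$ are joined modulo $N$ by a chain in this fibre. Likewise, a given Galois-invariant class in $H_1$ of the fibre is, for $K$ large, the class of a chain in the fibre that is closed modulo $N$.*

*Proof.* The two points correspond to $\gamma,\gamma'\in Z_x(F\otimes K)$. For $K$ large, Kummer theory on a curve in $Z_x$ gives a finite flat family over $\mathbf A^1_{F\otimes K}$ from $\gamma+Nu$ to $\gamma'+Nu'$. Its class relative to the two points can be prescribed.

Take its Weil restriction to $\mathbf A^1_F$. Geometrically, its ends are the products of the conjugate cycles. Modulo $N$ these are the two given points. Its projection to each factor is the original chain modulo $N$, since the degrees are $1$ modulo $N$. Taking $\gamma=\gamma'$ gives the second assertion. ∎

**Lemma 8.** *Let $b$ be a zero-cycle of degree zero on some $W_K$, and let $\tau$ be a trivialization of its image on $X^\sharp$. Suppose that each $\tau_v$ is the image of an algebraic trivialization of $b$, for $K$ large depending on $v$. Then for $K$ large, $b$ has a locally algebraic 2-trivialization.*

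*Proof.* Truncate $h(W_K/X^\sharp)$ to keep $H_0,H_1,H_2$, and take its homology on $X^\sharp$. The resulting complex $h'(W_K)$ has the same $H_0,H_1,H_2$ as $h(W_K)$. Let $\mathcal F$ be the direct limit of the homotopy fibres of $h'(W_K)\to h(X^\sharp)$.

Write $\mathcal H_i$ for the homology sheaves of $Z\to X^\sharp$. The Künneth formula filters $\mathcal F$ in three pieces. Two of them, $\mathcal F_1$ and $\mathcal F_2$, come from the sums of $\mathcal H_1$ and of $\mathcal H_2$ over the embeddings of $K$. They lie in degrees $\le-1$ and $\le-2$. In the limit they are induced from the trivial subgroup of $G_k=\operatorname{Gal}(\bar k/k)$.

The third piece is a subobject $\mathcal F_{11}$, in degrees $\le-2$. It comes from the sum of $\mathcal H_1\otimes\mathcal H_1$ over unordered pairs of distinct embeddings. For $G$ equal to $G_k$ or to a decomposition group $G_v$, we obtain an exact sequence
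$$H^{-1}(G,\mathcal F_{11})\to H^{-1}(G,\mathcal F)\xrightarrow{\,r\,}H^{-1}(\mathcal F_1)^G\to H^0(G,\mathcal F_{11})\to H^0(G,\mathcal F)\to0.$$

The module $H^{-1}(\mathcal F_1)$ is induced from the monodromy coinvariants of $H_1(Z_x)$, for a general $x\in X(k_v)$. By Lemma 7, for $G=G_v$ closed chains in that fibre already map onto the target of $r$. In particular $H^0(G_v,\mathcal F_{11})=H^0(G_v,\mathcal F)$.

The stabilizer in $G_k$ of a pair of distinct elements of $G_k$ has order $1$ or $2$. By Shapiro's lemma and passage to the limit, only pairs exchanged by an involution contribute to $H^i(G,\mathcal F_{11})$ for $i=-1,0$. Every involution is conjugate to the complex conjugation $c_v$ of a unique real place, and the centralizer of $c_v$ is $\langle c_v\rangle$. So the $G_k$-orbits of such pairs correspond bijectively to the pairs exchanged by one of the $c_v$. Hence
$$H^i(G_k,\mathcal F_{11})\simeq\bigoplus_{v\text{ real}}H^i(G_v,\mathcal F_{11})\qquad(i=-1,0),$$
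and the local groups vanish at the other places.

The obstruction to lifting $\tau$ lies in $H^0(G_k,\mathcal F)$. It vanishes locally, so it is zero. At each place, a lift $\tilde\tau$ differs from the given algebraic lift by a closed chain in a fibre and an element of $H^{-1}(G_v,\mathcal F_{11})$. Changing $\tilde\tau$ globally removes the latter at all real places.

Thus each $\tilde\tau_v$ becomes algebraic for $K$ large. By Proposition 4(i), at a fixed level its truncation is already algebraic at almost all places. So one field $K$ works for all places. ∎

Below, a zero-cycle is presented as $\sum n_P P$, where each $P$ is a point with values in a finite extension $L_P$ of $k$. A *lift* is obtained by lifting each $P$ to $W_K(L_P)$.

**Lemma 9.** *Let $S$ be a finite set of places. A class in $A_0(X)$ that vanishes over $k_v$ for all $v\in S$ has a representative $z$ on $X^0$ with the following property. For $K$ large, any given lift of $z$ has an algebraic trivialization over each $k_v$, $v\in S$, lying over $X^0$.*

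*Proof.* Apply the last assertion of Lemma 2 to $X$ over each $k_v$. We obtain strings joining two fixed reduced $k$-subschemes $\xi^-$ and $\xi^+$, whose difference is the given class. The disjoint union of the paths of a string is, after a change of embedding, a single path from $\xi^-\sqcup c_v$ to $\xi^+\sqcup c_v$.

By Bertini's theorem, we can add reduced points to $c_v$ so that it becomes a complete intersection in $X\times\mathbf P^r$, contained in $X\times\mathbf A^r$. We take the same multidegree for all $v$. These complete intersections are parametrized by an affine open subset $Q$ of an affine space.

Apply Lemma 1(i) to the maps $c\mapsto\xi^\mp\sqcup c$. The space $D_d$ has $k_v$-points for $v\in S$ and is étale over the rational variety $Q_d$. By weak approximation there is a general $k$-point of $Q_d$ lifting to each $D_d(k_v)$. Let $\bar E$ be the smooth compactification of the corresponding curve. Then $\mathcal O(e_1-e_0)$ is an $N$-th power in each $\operatorname{Pic}(\bar E_{k_v})$. Over a dense open set $E^0$, the universal subscheme is finite étale and maps to $X^0$.

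Let $\mathcal A$ be sufficiently ample on $\bar E$. Choose a section $s_0$ of $\mathcal A$, and local sections $s_v^N$ of $\mathcal A^N(e_1-e_0)$, all with zeros in $E^0$. Take a global section $s$ with reduced divisor, close to each $s_v^N$. Let $z$ be the image in $X$ of $\operatorname{div}s-N\operatorname{div}s_0$.

Fix $K$ so large that the finite scheme over $\operatorname{div}s_v^N$ lifts to $W_K$. By smoothness, the lift extends over an étale neighbourhood of $s_v^N$ in the space of sections. Its cycle at $s_v^N$ is divisible by $N$.

Now apply rigidity: a homotopy invariant presheaf with transfers, killed by $N$, has the same value on the henselization of affine space at a rational point as at that point ([SV96], Theorem 4.4). Use it for the Suslin homology modulo $N$ of $W_K|_{X^0}$. For $s$ close enough, one local lift of $z$ is divisible by $N$. Lemma 7 gives the same for any other lift. ∎

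**Proposition 10.** *There is an integer $n_0$ with the following property. Among any $n_0$ locally trivial classes in $A_0(X)$, two have a difference represented by a cycle whose lift to some $W_K$ has a locally algebraic 2-trivialization.*

*Proof.* Let $\mathcal G$ be the homotopy fibre of $h(V)\to h(X^\flat)$. It lies in degrees $\le-1$. The module $M=H^{-1}(\mathcal G)$ consists of the monodromy coinvariants of $H_1$ of a general fibre of $V\to X$. The cycle $\gamma-\gamma'$ defines an $M$-torsor over $V\times_{X^\flat}V$. This torsor is geometrically connected, as one sees by moving $\gamma$ in a general fibre.

Choose a finite set $S$, containing the infinite places and those over $\ell$, such that these objects extend over $O_S$ with locally constant homology. By the Lang–Weil estimates we may require two further properties for $v\notin S$.

- Every point of $X$ over a finite extension of $k_v$ lifts to an integral point of $V$. This uses the splitness of the fibres.
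- Every class in $H^1(\mathbf F_v,M)$ is the fibre of the above torsor at an integral point.

Let $\Phi$ be the group $H^0$ of the homotopy fibre of
$$R\Gamma(O_S,h(X^\flat))\to\bigoplus_{v\in S}R\Gamma(k_v,h(X^\flat)).$$
It is finite. We take $n_0=|\Phi|+1$.

Represent each class by a cycle as in Lemma 9. At each $v\notin S$, lift its local points to integral points of $V$. These lifts extend every $P$ to an $O_{L_P,S}$-point of $X^\flat$; the extension is unique at almost all places. Together with the trivializations at $S$, this defines an element of $\Phi$.

Two of these elements are equal. Let $z$ be the difference of the corresponding cycles. It has a trivialization $\tau$ on $X^\flat$ over $O_S$, which at the places of $S$ comes from Lemma 9. Let $b$ be a lift of $z$. It remains to check the hypothesis of Lemma 8 at $v\notin S$.

The integral lift $\tilde z_v$ to $V$, together with $\tau_v$, defines a class in
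$$H^0(O_v,\mathcal G)=H^1(\mathbf F_v,M).$$
Adding a suitable $\gamma-\gamma'$ to $\tilde z_v$ makes this class zero. Then $\tau_v$ is the image of a trivialization of $\tilde z_v$ on $V$.

The homotopy (1) contracts $V$ to a point of $X^\sharp$. Hence on $X^\sharp$, the trivialization $\tau_v$ is that of the chain $\tilde z_v\times\mathbf A^1$. This chain lies on $Z$, and so maps to $W_K$. Its boundary differs from $b$ by transfers of differences of points in the same fibre, and by a cycle of degree zero over $x_0^\sharp$. Lemma 7 fills these in by chains in fibres. ∎

## §4. Proof of the theorem

The group $A_0(X)$ has finite exponent, so it suffices to treat one prime $\ell$. Restriction to an extension of degree prime to $\ell$ is injective on $\ell$-primary torsion. We may therefore suppose that $X$ has a rational point $x_0$, that $\mu_\ell\subset k$, and that $k$ has a complex place. Choose $N$ killing the $\ell$-primary part of $A_0(X)$.

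By Proposition 10, it is enough to prove the following.

*If a zero-cycle $b$ of degree zero on $W_K$ has a locally algebraic 2-trivialization $\tau$, then its image $z$ lies in $N\cdot CH_0(X)$.*

Enlarge $K$ so that $n=[K:k]$ is even and at least $6$, and so that $W_K$ has a rational point $w_0$.

**The degenerate curve.** Embed $\operatorname{Spec}K$ in $\mathbf P^1$, and let
$$C_0=(\mathbf P^1\times\{0,\infty\})\cup(\operatorname{Spec}K\times\mathbf P^1)\subset\mathbf P^1\times\mathbf P^1.$$
This nodal curve has genus $n-1$. Its dualizing sheaf $\mathcal O(n-2,0)$ is a square. Mark rational points $c_0$ and $c_\infty$ on the two horizontal lines.

A point of $W_K$ over $x\in X$ is a map $f:C_0\to X$ that contracts these lines to $x$ and $x_0$ and is very free on the other components. Then $H^1(C_0,f^*T_X(-c_\infty))=0$, and $W_K$ is open in the scheme of maps sending $c_\infty$ to $x_0$.

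Embed $C_0$ by a sufficiently ample complete linear system. Over a neighbourhood in the Hilbert scheme of two-pointed nodal curves, take the étale scheme of square roots of the dualizing sheaf. Let $\mathcal M$ be the component containing our curve and its root. It is smooth over the stack of nodal curves. Its geometric monodromy group is the stabilizer of the theta characteristic in $\mathrm{Sp}(\mathbf Z)$.

Let $\mathcal W$ be the component containing $W_K$ of the scheme of unobstructed pointed maps to $X$, relative to $\mathcal M$. We claim that the generic fibre of $\mathcal W\to\mathcal M$ is geometrically irreducible.

The second projection $\varphi:C_0\to\mathbf P^1$ satisfies $H^1(\varphi^*\mathcal O(1)(-c_\infty))=0$. So it deforms along $\mathcal M$. On the generic curve, the pointed maps of degree $n$ with this vanishing form a geometrically irreducible variety, fibred over an open subset of $\operatorname{Pic}^n$. Composing them with the maps in $Z$ sends a geometrically irreducible variety to the generic fibre of $\mathcal W$. That fibre is smooth and connected, which proves the claim.

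**Deforming the cycle.** Write $b=\sum n_Pw_P$, including the two terms $w_0-w_0$. Form the product over $\mathcal M$ of the relative Weil restrictions $R_{L_P/k}\mathcal W$. Let $T$ be an affine neighbourhood of the rational point $t_0$ given by $b$. Over $T$ we have a family of curves, a family $\mathcal W_T$ with a section, and a relative zero-cycle, still denoted $b$.

By base change, $\tau$ extends over an étale neighbourhood $T'$ of $t_0$ with the same residue field. Take $Y$ as in Proposition 4(ii). Apply Lemma 2 to it, and then Lemma 1(i) to the relative Hilbert schemes over $T$. Pass to the agreement space with $\tau$.

We obtain a smooth algebraic space $\mathcal D\to T'$, at every point of which $\tau$ is algebraic. An open subset of $Y$ maps to its fibre over $t_0$. The space of components of the fibres is étale over $T'$. After refining $T'$ and shrinking $\mathcal D$, we may thus suppose:

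(∗) *All fibres of $\mathcal D\to T'$ are geometrically irreducible, and the fibre over $t_0$ has points in all completions.*

The passage to $T'$ may have reduced the monodromy. We recover it as follows. Over a dense open set $T^0\subset T$, the sheaves $H_1$ and $H_2$ of $\mathcal W_T$ are locally constant. The stack of 2-trivializations of $b$ is there an $H_2$-gerbe over an $H_1$-torsor. This torsor is connected on the geometric generic fibre of $T\to\mathcal M$, because $b$ has a freely moving point of multiplicity one.

After shrinking $T^0$, the gerbe has a faithful vector bundle. Let $T''$ be its frame bundle. Then $T''\to\mathcal M$ has geometrically irreducible generic fibre, so it has the same monodromy as $\mathcal M$. It carries a 2-trivialization $\tau''$. Every field-valued point of $T^0$ equipped with a 2-trivialization lifts to $T''$.

**Choosing a closed point.** Take two formal arcs in $T'$ with generic points over $T^0$. The first is defined over $k$ and centred at $t_0$. The second is defined over a finite extension and is transverse to the divisor of irreducible one-nodal curves. Lift their generic points, equipped with $\tau$, to $T''$.

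By Bertini's theorem, there is a smooth projective geometrically irreducible curve $R$, with a rational map to $T''$, that approximates these arcs at points $r_0\in R(k)$ and $r_1$. We may also require the same monodromy modulo $2\ell$. Agreement spaces are étale. So, for a close enough approximation, the family and $\tau''$ come from $(T',\tau)$ on punctured étale neighbourhoods of $r_0$ and $r_1$ with unchanged residue fields. These neighbourhoods map to $T'$, with $r_0$ mapping to $t_0$.

Apply Proposition 4(i) over $k(R)$. Outside a finite set $\{r_0,r_1\}\sqcup\Theta$, we get a smooth family with geometrically irreducible fibres, at whose points $\tau''$ is algebraic. Enlarge $\Theta$ so that outside this set the curves are smooth and the fibres of $\mathcal W$ are geometrically irreducible.

By Riemann–Roch, choose $g:R\to\mathbf P^1$ such that:

- its only pole is $r_0$, of order $m$ prime to $\ell$;
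- it vanishes on $\Theta$;
- it is étale with value $1$ at $r_1$.

Let $S'$ be a large finite set of places outside which all these data have good models. Let $v_1\notin S'$ split completely in $k(r_1)$. Use Hilbert irreducibility with strong approximation off a complex place ([Ek90]) to choose $u\in O_{S'}$. We require that $u$ be small at the noncomplex places of $S'$ and that $v_1(u-1)=1$. We also require that $\beta=g^{-1}(1/u)$ be a closed point at which the monodromy modulo $2\ell$ is preserved.

Put $F=k(\beta)$. The curve $C$ over $\beta$ is general in the sense of §2, with a nodal prime above $v_1$.

The 2-trivialization $\tau''_\beta$ is locally algebraic. At complex places there is nothing to prove. At the other places over $S'$, the point $\beta$ is close to $r_0$, and we use (∗) and the implicit function theorem. At the remaining places, $\beta$ does not reduce into $\Theta$, because $u$ is integral. There we apply Lang–Weil and Hensel's lemma. We use $\mathcal D$ if $\beta$ reduces to $r_0$ or $r_1$, and the family from Proposition 4(i) otherwise.

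**The norm argument.** Let $W$ and $b_\beta$ be the fibres at $\beta$, and let $\zeta=c_0-c_\infty$. For every finite extension $L/F$, the universal map $W\times C\to X$ defines a pairing
$$\langle\ ,\ \rangle:h_0(W_L)\times\operatorname{Pic}(C_L)\to CH_0(X_L).$$
The cycles $\langle b,\zeta\rangle$ form a family over $R$ whose value at $r_0$ is $z$. Since $\beta$ is linearly equivalent to $mr_0$,
$$\operatorname{Cores}_{F/k}\langle b_\beta,\zeta\rangle=mz.$$

Apply Proposition 4(iii) to $b_\beta$, and then Proposition 5 to the resulting variety $D$ and to $\zeta$. We obtain a field $L$ and an equality $m'\zeta=\operatorname{Cores}_{L/F}\zeta'$, with $m'$ prime to $\ell$. Moreover $D_L$ has a zero-cycle of degree prime to $\ell$, which can be moved into any dense open set. By transfer, $b_\beta$ is divisible by $N$ in $h_0(W_L)$.

The projection formula now gives
$$mm'z=\operatorname{Cores}_{L/k}\langle b_\beta,\zeta'\rangle\in N\cdot CH_0(X).$$
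As $mm'$ is prime to $\ell$, the theorem is proved. ∎

## §5. The finiteness conjecture over number fields

Call a finite place *bad* if $X$ does not have good, separably rationally connected reduction there. There are finitely many bad places.

**Corollary 11.** *Keep the hypotheses of the theorem, and let $n$ be the product of the residue characteristics of the bad places. Then $A_0(X)\otimes\mathbf Z[1/n]$ is finite. If $A_0(X_{k_v})$ is finite at each bad place, then $A_0(X)$ is finite.*

*Proof.* The local group is zero at the good places ([KoSz03]) and finite at the infinite places (see [CT05], §5). At a place over $p$, its prime-to-$p$ part is finite ([SaSa10]; see [CT11] for arbitrary reduction). Apply the theorem. ∎

This applies in particular to geometrically rational varieties and to Fano varieties with a rational point, in every dimension.

*Remark.* Three points separate this result from the full conjecture. It assumes (Ш). It does not treat the $p$-primary part of the local groups over $p$. Without a zero-cycle of degree one, the proof covers only the primes $\ell$ that do not divide the index of $X$.

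Over number fields, finiteness for geometrically rational surfaces is due to Colliot-Thélène [CT83], following Bloch. For quadric fibrations over curves, see [PaSu95], and for tori of dimension three, see [Me08]. These results are unconditional. I know of no earlier result for arbitrary rationally connected varieties that does not assume a finite generation conjecture for Chow groups or $K$-groups. Over global function fields, Tian and Xu [TX26] prove the cohomological local–global principle for zero-cycles, given a smooth projective model.

Several ideas used here have earlier sources.

- The smoothing of Galois-stable configurations of rational curves is due to Kollár [Ko99].
- Tian and Xu [TX26] glue two very free curves at both ends and deform the resulting curve of genus one. The curve $C_0$ is the analogue for a whole Galois orbit.
- Lemma 1 combines Suslin–Gabber rigidity with Nash's use of tubular neighbourhoods.
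- Producing points from small Selmer groups and (Ш) is Swinnerton-Dyer's method; see [HS16] for Kummer varieties. The dihedral parity statement is due to Mazur and Rubin [MR07].
- The last step is the classical norm argument for the vanishing of symbols over finite fields.

## Bibliography

[Be86] A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections complètes, Lecture Notes in Math. **1194** (1986), 8–18.

[CD16] D.-C. Cisinski and F. Déglise, Étale motives, Compositio Math. **152** (2016), 556–666.

[CT83] J.-L. Colliot-Thélène, Hilbert's theorem 90 for $K_2$, with application to the Chow groups of rational surfaces, Invent. math. **71** (1983), 1–20.

[CT05] J.-L. Colliot-Thélène, Un théorème de finitude pour le groupe de Chow des zéro-cycles d'un groupe algébrique linéaire sur un corps $p$-adique, Invent. math. **159** (2005), 589–606.

[CT11] J.-L. Colliot-Thélène, Groupe de Chow des zéro-cycles sur les variétés $p$-adiques, Séminaire Bourbaki, Astérisque **339** (2011).

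[Ek90] T. Ekedahl, An effective version of Hilbert's irreducibility theorem, Progr. Math. **91** (1990), 241–249.

[HS16] Y. Harpaz and A. Skorobogatov, Hasse principle for Kummer varieties, Algebra Number Theory **10** (2016), 813–841.

[HW16] Y. Harpaz and O. Wittenberg, On the fibration method for zero-cycles and rational points, Ann. of Math. **183** (2016), 229–295.

[JP76] W. Jones and B. Parshall, On the 1-cohomology of finite groups of Lie type, Proceedings of the Conference on Finite Groups, Academic Press, 1976, 313–328.

[Ko99] J. Kollár, Rationally connected varieties over local fields, Ann. of Math. **150** (1999), 357–367.

[KoSz03] J. Kollár and E. Szabó, Rationally connected varieties over finite fields, Duke Math. J. **120** (2003), 251–267.

[Me08] A. Merkurjev, R-equivalence on three-dimensional tori and zero-cycles, Algebra Number Theory **2** (2008), 69–89.

[Mo19] A. Morgan, Quadratic twists of abelian varieties and disparity in Selmer ranks, Algebra Number Theory **13** (2019), 839–899.

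[MR07] B. Mazur and K. Rubin, Finding large Selmer rank via an arithmetic theory of local constants, Ann. of Math. **166** (2007), 579–612.

[PaSu95] R. Parimala and V. Suresh, Zero-cycles on quadric fibrations: finiteness theorems and the cycle map, Invent. math. **122** (1995), 83–117.

[PR12] B. Poonen and E. Rains, Random maximal isotropic subspaces and Selmer groups, J. Amer. Math. Soc. **25** (2012), 245–269.

[Ro11] M. Romagny, Composantes connexes et irréductibles en familles, Manuscripta Math. **136** (2011), 1–32.

[SaSa10] S. Saito and K. Sato, A finiteness theorem for zero-cycles over $p$-adic fields, Ann. of Math. **172** (2010), 1593–1639.

[SV96] A. Suslin and V. Voevodsky, Singular homology of abstract algebraic varieties, Invent. math. **123** (1996), 61–94.

[TX26] Z. Tian and Z. Xu, Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties, arXiv:2612.03876.
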